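# Hall plateaux of the 2D Coulomb gas in a large magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the current driven by a weak electric field in a planar electron gas with unscreened $1/|x|$ repulsion, a smooth external potential and a large magnetic field. The starting point is the many-body Schrödinger equation. The estimates are uniform in the volume and no spectral gap is assumed. For a class of disordered potentials, the Hall conductivity equals the integer $n$, up to a power of the magnetic length, on a fixed interval of filling factors around $n$. For periodic potentials with the symmetries of the square we obtain the whole Hall curve. Outside a discrete set of filling factors, the longitudinal conductivity vanishes and the Hall conductivity is the percolation level of the magnetic Thomas–Fermi density. Unless the potential is constant, this continuous curve has a plateau at every positive integer. It increases strictly between plateaux.

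## 1. Introduction

As the filling factor $\nu$ of a two-dimensional electron gas varies, its Hall conductivity stays at integer values on whole intervals. Our aim is to obtain this behaviour from the dynamics generated by
$$
H=\sum_{j=1}^N\Big\{\big(i\hbar\nabla_j+\tfrac b2x_j^\perp\big)^2+V(x_j)\Big\}+2\pi l_b^2\sum_{j<k}w(x_j-x_k),\qquad w(x)\simeq\frac1{2\pi|x|},
$$
where $l_b=\sqrt{\hbar/b}$ is the magnetic length. We use the scaling of Périce and Rougerie [23]: $\hbar b=1$, $l_b\to0$, and a particle density of order $l_b^{-2}$. The Landau gap, the external potential and the mean Coulomb field are then comparable. For smooth $w$, it is shown in [23] that the corresponding Hartree dynamics leads to the drift equation
$$
\partial_t\rho+\nabla^\perp(V+w\star\rho)\cdot\nabla\rho=0. \tag{1.1}
$$

No integer appears in (1.1). Integers enter through the initial state. In this regime the ground state density, measured as a local filling factor, minimizes the magnetic Thomas–Fermi functional of Lieb, Solovej and Yngvason [20]; see also [22]. The minimizer $\rho_*$ splits the sample into *incompressible* regions, where $\rho_*$ is an integer, and *compressible* ones, where the potential is perfectly screened.

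Now apply a small electric field $E$. Formally, the mean transport current is $\rho_*(E+\nabla\Phi)^\perp$, where $\Phi$ is the induced potential. This current must be divergence free, so it follows the level sets of $\rho_*$. Closed level lines carry no net current. One therefore expects
$$
J=\sigma E^\perp,\qquad \sigma=\text{the level at which }\rho_*\text{ percolates}. \tag{1.2}
$$
A plateau should occur when an incompressible region percolates.

This picture comes from the physics literature. Screening in a Landau level was analysed by Efros [11] and by Chklovskii, Shklovskii and Glazman [6], and its consequences for transport by Cooper and Chalker [8]. The concentration of the current at the percolation level appears, for phenomenological local conductivities, in [10, 24, 26]. We derive (1.2) from the $N$-body problem.

Rigorous results on the Hall effect fall mostly into two groups. For independent electrons, plateaux follow from Anderson localization [1, 4, 13]. For interacting lattice fermions, quantization is known under a many-body gap assumption [3, 16], or for weak short-range perturbations of a gapped system [14, 21]. A Hartree–Fock result of the latter type in the continuum is in [9]. A gap fixes the density, so results of this second group do not describe the dependence on $\nu$. We know of no earlier theorem giving plateaux, or the curve between them, for the continuum Coulomb gas.

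The proof treats the energy above the ground state as a modulated energy. Such functionals were developed for Coulomb flows by Serfaty [25], and used for quantum dynamics by Golse and Paul [15] and, with magnetic fields, by Ben Porat [5]. As in Laughlin's argument [18], the current may be measured across any family of curves winding around the sample. We choose curves inside the percolating set. If that set is incompressible, moving charge in it costs an energy *linear* in the displaced charge, and the energy balance closes by Grönwall's lemma. If it is compressible, we use boundary-layer test functions in the spirit of [12]. Neither case requires solving (1.1) or describing the quantum state of the compressible regions.

## 2. Main results

### 2.1. Model and scaling

**Notation 2.1 (Model).** Let $\hbar=b^{-1}=l_b\le1$, and let $h:=2\pi l_b^2$ be the area per flux quantum. We work on $\mathbb T_L=\mathbb R^2/L\mathbb Z^2$, with $L\ge1$, $L^2/h$ an integer, and magnetic periodic boundary conditions. We write $x^\perp=(-x_2,x_1)$, $\mathbb N=\{0,1,\dots\}$ and
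$$
\operatorname{av}(g)=L^{-2}\int_{\mathbb T_L}g,\qquad \Lambda=\sqrt{-\Delta},\qquad \|g\|_{1/2}^2=\operatorname{av}(g\Lambda g).
$$
The periodic Coulomb potential $w$ is the mean-zero Green function of $\Lambda$. A different coupling constant can be absorbed in a dilation.

A constant electric field $E\in\mathbb R^2$ is switched on at time $0$ through the vector potential:
$$
P_t=-il_b\nabla-\frac{x^\perp}{2l_b}-\frac{tE}{l_b},\qquad
H(t)=\sum_{j=1}^N\big(P_{t,j}^2+V(x_j)\big)+h\sum_{j<k}w(x_j-x_k).
$$
Locally this is gauge equivalent to adding $E\cdot x$ to $V$. The operator $H(t)$ acts on antisymmetric functions of $N=\lfloor\nu L^2/h\rfloor\ge 1$ variables. On the time scale of (1.1), the Schrödinger equation is
$$
il_b^2\,\partial_t\Psi=H(t)\Psi .
$$
Let $\gamma$ be the one-body density matrix of $\Psi$, so that $0\le\gamma\le1$ and $\operatorname{Tr}\gamma=N$. Put $\langle O\rangle=hL^{-2}\operatorname{Tr}[O\gamma]$. The local filling factor, the current density and its time average are
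$$
\rho(t,x)=h\gamma(t;x,x),\qquad J(t)=\frac2{l_b}\langle P_t\rangle,\qquad J_T=\frac1T\int_0^TJ(t)\,dt .
$$
The relation $J=\sigma E^\perp$ means that the Hall conductivity is $\sigma$ conductance quanta and that the longitudinal conductivity is zero. ⋄

**Notation 2.2 (Magnetic Thomas–Fermi theory).** The Landau levels are $2n+1$, $n\in\mathbb N$. The gaps are $\mathcal I_0=(-\infty,1)$ and $\mathcal I_n=(2n-1,2n+1)$ for $n\geq1$. Let
$$
p(s)=\sum_{n\ge0}(s-2n-1)_+ .
$$
Its subdifferential $\partial p$ equals $\{n\}$ on $\mathcal I_n$ and $[n,n+1]$ at $2n+1$. Its Legendre transform $p^*$ is the piecewise linear function on $\mathbb R_+$ with $p^*(n)=n^2$. We denote by $\rho_*$ the minimizer of
$$
\mathcal E[\rho]=\operatorname{av}\Big(p^*(\rho)+V\rho+\tfrac12\rho\,w\star\rho\Big),\qquad\rho\ge0,\quad\operatorname{av}(\rho)=\nu .
$$
It is characterized by the existence of a function $u$ with
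$$
\rho_*\in\partial p(u),\qquad\rho_*+\Lambda u=f:=\nu-\Lambda V. \tag{2.1}
$$
Thus $u=\lambda-V-w\star\rho_*$ is the local chemical potential, where $\lambda$ is a constant. If $\lambda$ is not unique, we fix any admissible value. Periodic functions are freely viewed as functions on $\mathbb R^2$. ⋄

**Notation 2.3 (Admissible data).** We assume that $V$ is smooth and that
$$
\|V\|_{C^3}\le K,\qquad K^{-1}\le\nu\le K .
$$
We call $(l_b,L,E,\Psi(0))$ *admissible* if $\|\Psi(0)\|=1$ and
$$
l_b^{1/4}\le|E|\le1,\qquad \frac h{L^2}\Big(\langle\Psi(0),H(0)\Psi(0)\rangle-\inf\operatorname{spec}H(0)\Big)\le|E|^2 .
$$
Any ground state satisfies the second condition. Constants $C,c>0$ depend only on $K$ unless stated otherwise. They never depend on the admissible data, and in particular not on $L$. ⋄

### 2.2. Results

**Theorem 2.4 (Quantized transport through an incompressible network).** *Let $n\in\mathbb N$, $0<\kappa\le1$ and $R>0$. Assume that every connected component of*
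$$
\{x\in\mathbb R^2:\ \operatorname{dist}(u(x),\mathbb R\setminus\mathcal I_n)<\kappa\}
$$
*has diameter at most $R$. There is $C=C(K,\kappa,R)$ such that, for all admissible data and all $T>0$,*
$$
\big|J_T-nE^\perp\big|\le\frac{C|E|}{T}\,e^{C|E|T}. \tag{2.2}
$$

With $|E|=T^{-1}=l_b^{1/4}$, the conductivity is quantized up to $O(l_b^{1/4})$, uniformly in the volume. The hypothesis can be checked directly on $V$.

**Corollary 2.5 (Plateaux in a disordered potential).** *Let $0<V_0\le1$ and $R>0$. Assume that $|V|\le3/2$ and that*

- *the components of $\{|V|>V_0/4\}$ have diameter at most $R$;*
- *every disc of radius $R$ contains a point where $V\ge V_0$ and a point where $V\le-V_0$.*

*There are $\nu_0>0$ and $C$, depending only on $K,V_0,R$, such that (2.2) holds whenever $n\ge1$ and $|\nu-n|\le\nu_0$.*

For example, take $L$ even and
$$
V=\sum_{k\in\mathbb Z^2}(-1)^{k_1+k_2}\,\omega_k\,\varphi(\cdot-k-\zeta_k).
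$$
Here $\varphi\ge0$ is a smooth bump of height $1$ supported in $B(0,1/4)$. The amplitudes $\omega_k\in[V_0,3/2]$ and the displacements $|\zeta_k|\le1/8$ are arbitrary $L$-periodic families. The corollary holds for every realization. The oscillation of $V$ may exceed the Landau gap.

We next describe the whole curve. Call a function *square symmetric* if it is $L_0\mathbb Z^2$-periodic and invariant under $(x_1,x_2)\mapsto(-x_1,x_2)$ and $(x_1,x_2)\mapsto(x_2,x_1)$. A *crossing* is a path joining the two sides of the strip $0\le x_1\le L_0/2$ inside that strip. The percolation level of a continuous square symmetric function $g$ is
$$
\operatorname{Perc}(g)=\sup_{\mathcal C\text{ crossing}}\ \min_{\mathcal C}g .
$$
If $V$ is square symmetric and $L\in L_0\mathbb N$, uniqueness shows that $\rho_*$ is square symmetric and independent of $L$. We prove below that it is continuous.

**Theorem 2.6 (The Hall curve).** *Let $V$ be smooth, square symmetric and not constant. For $\nu>0$ set*
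$$
\sigma(\nu)=\operatorname{Perc}(\rho_*),\qquad\mathcal P_n=\{\nu>0:\ \sigma(\nu)=n\}.
$$

*(a) The function $\sigma$ is continuous and nondecreasing, $\sigma(0+)=0$, and $|\sigma(\nu)-\nu|\le\|\Lambda V\|_\infty$. For every $n\ge1$, $\mathcal P_n$ is a compact interval of positive length. Outside $\bigcup_{n\geq0}\mathcal P_n$, $\sigma$ is strictly increasing.*

*(b) If $\nu$ is not an endpoint of one of the $\mathcal P_n$, then*
$$
\lim_{T\to\infty}\ \limsup_{\varepsilon\to0}\ \sup\ \frac{|J_T-\sigma(\nu)E^\perp|}{|E|}=0, \tag{2.3}
$$
*where the supremum is over all admissible data with $L\in L_0\mathbb N$ and $|E|\le\varepsilon$.*

In particular one may take the thermodynamic limit first, then $l_b\to0$, then $E\to0$, and finally $T\to\infty$.

For $V=0$ the curve is the classical line $\sigma=\nu$. Any non-constant symmetric potential, however weak or strong, creates all the integer plateaux. They are joined by transitions of positive width. If $\operatorname{dist}(\nu,\mathbb N)>\|\Lambda V\|_\infty$, then $(\rho_*,u)=(f,2\lfloor\nu\rfloor+1)$ solves (2.1), and explicitly $\sigma(\nu)=\nu+\operatorname{Perc}(-\Lambda V)$.

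**Remark 2.7 (Scope).** These results are asymptotic in $l_b$ and concern the time scale of (1.1). They do not give the zero-frequency Kubo conductivity at fixed $l_b$, which may be sensitive to tunnelling on much longer times. They say nothing about fractional plateaux, which involve the interaction energy at distance $l_b$, of order $l_b$ here. For disordered potentials we treat the plateaux only. ⋄

### 2.3. Organisation of the paper

Section 3 studies (2.1) and proves Theorem 2.6(a). Section 4 shows what the excess energy controls. Section 5 derives the balance law for the current. Section 6 applies it to suitable test functions and concludes the proofs.

## 3. Magnetic Thomas–Fermi theory and percolation

In this section any $L>0$ and $0<\nu\le K$ are allowed. We set $D_zg=g(\cdot+z)-g$ and recall that
$$
\Lambda g(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R^2}\frac{g(x)-g(y)}{|x-y|^3}\,dy .
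$$
Hence $\Lambda g\ge0$ at a maximum of $g$.

### 3.1. Regularity and comparison

**Lemma 3.1 (Existence and first bounds).** *Equation (2.1) has a solution. The density $\rho_*$ is the unique minimizer of $\mathcal E$, and $u$ is unique up to a constant. Moreover*
$$
\|\rho_*-\nu\|_\infty\le\|\Lambda V\|_\infty,\qquad\|u\|_{W^{1,\infty}}+|\lambda|\le C,
$$
*and, for every unit vector $\mathbf e$ and every $y>0$,*
$$
(\partial_{\mathbf e}u)_+\le e^{-y\Lambda}(\partial_{\mathbf e}u)_++Cy\quad\text{a.e.} \tag{3.1}
$$

*Proof.* Let $\beta_\varepsilon(s)$ be $\varepsilon s$ plus a symmetric mollification of $p'$ at scale $\varepsilon<1$. Convex minimization in $H^{1/2}(\mathbb T_L)$ and a bootstrap give a smooth solution of
$$
\rho_\varepsilon+\Lambda u_\varepsilon=f,\qquad\rho_\varepsilon=\beta_\varepsilon(u_\varepsilon).
$$
Evaluating at the extrema of $u_\varepsilon$ gives $\min f\le\rho_\varepsilon\le\max f$.

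At a maximum of $D_z(u_\varepsilon+V)$ we have $D_z\rho_\varepsilon=-\Lambda D_z(u_\varepsilon+V)\le0$, hence $D_zu_\varepsilon\le0$. Therefore $D_z(u_\varepsilon+V)\le\max D_zV$ for all $z$. This bounds the Lipschitz constant and the oscillation of $u_\varepsilon$. Since $\rho_\varepsilon$ has mean $\nu$, $u_\varepsilon$ takes a value in $[0,2\nu+2]$, so it is bounded.

The functions $D_z\rho_\varepsilon$ and $D_zu_\varepsilon$ have the same sign. Kato's inequality thus gives $\Lambda(D_zu_\varepsilon)_+\le|z|\,\|\nabla f\|_\infty$, whence
$$
(D_zu_\varepsilon)_+\le e^{-y\Lambda}(D_zu_\varepsilon)_++Cy|z| .
$$
Along a subsequence, $u_\varepsilon$ converges uniformly and $\rho_\varepsilon$ weakly-$*$ to a solution of (2.1). Dividing the limiting inequality by $|z|$ and letting $z\to0$ along $\mathbf e$ gives (3.1).

For any solution of (2.1) and any competitor $\rho$, convexity gives
$$
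\mathcal E[\rho]-\mathcal E[\rho_*]\ge\tfrac12\operatorname{av}\big((\rho-\rho_*)\,w\star(\rho-\rho_*)\big).
$$
This proves the uniqueness claims. Finally, every admissible $u$ takes a value in $[1,2\nu+1]$, and $\lambda=\operatorname{av}(u+V)$. ∎

Although $\partial p$ is a staircase, the density has no jumps. This is related to the separation of phases in the two-phase fractional obstacle problem [2]. We give a direct proof.

**Lemma 3.2 (Hölder continuity).** *There is $\alpha=\alpha(K)\in(0,1)$ such that $\|\rho_*\|_{C^\alpha}\le C$. Consequently $u\in C^{1,\alpha}$, (2.1) holds everywhere, and $\rho_*$ is smooth on the open set $\{\rho_*\notin\mathbb N\}$.*

*Proof.* Let $Z=\{u\in2\mathbb N+1\}$, and let $A=A(K)\ge1$ bound $\operatorname{Lip}u$.

**Step 1: decay of $\nabla u$ at $Z$.** We claim that for some $\alpha\in(0,1/2]$,
$$
\|\nabla u\|_{L^\infty(B(x_0,\alpha2^{-k}))}\le A2^{-k\alpha}\qquad\text{for all }x_0\in Z,\ k\in\mathbb Z. \tag{3.2}
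$$
This is clear for $k\le0$. If the claim is false, then along a sequence $\alpha\to0$ there are solutions, points $x_0$ and integers $k\ge0$ such that (3.2) holds up to $k$ and fails at $k+1$. Set
$$
r=\alpha2^{-k},\qquad m=A2^{-k\alpha},\qquad\tilde u(x)=\frac{u(x_0+rx)-u(x_0)}{rm}.
$$
Then $r/m\le\alpha$ and $|\nabla\tilde u|\le\max(1,2|x|)^\alpha$. Also, for some unit vector $\mathbf e$, we have $\partial_{\mathbf e}\tilde u>2^{-\alpha}$ on a subset of $B(0,1/2)$ of positive measure. By (3.1) with $y=r$, there is $x_1\in B(0,1/2)$ such that
$$
2^{-\alpha}\le\big(e^{-\Lambda}(\partial_{\mathbf e}\tilde u)_+\big)(x_1)+C\alpha .
$$
The kernel of $e^{-\Lambda}$ is a probability density comparable to $(1+|x|)^{-3}$. Together with the upper bound on $|\nabla\tilde u|$, this forces $\partial_{\mathbf e}\tilde u\to1$ in $L^1_{\rm loc}$, and then $\nabla\tilde u-\mathbf e\to0$ in $L^1_{\rm loc}$. Along a subsequence $\mathbf e$ converges, and $\tilde u\to\mathbf e\cdot x$ locally uniformly, with $|\tilde u|\le C(1+|x|)^{3/2}$.

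Let $\zeta\ge0$ be a smooth function of integral $1$ supported in $B(0,1)$. With $\mathbf e$ now the limiting vector, let $\zeta'=\zeta(\cdot-2\mathbf e)-\zeta(\cdot+2\mathbf e)$. Since $\zeta'$ has integral zero, $|\Lambda\zeta'|\le C(1+|x|)^{-4}$ and $\int x\,\Lambda\zeta'=0$. Hence $\int\tilde u\,\Lambda\zeta'\to0$.

On the other hand, write $u(x_0)=2n+1$. Then $\rho_*\ge n+1$ where $\tilde u>0$, and $\rho_*\le n$ where $\tilde u<0$. So eventually
$$
m\int\tilde u\,\Lambda\zeta'=\int(f-\rho_*)(x_0+rx)\,\zeta'(x)\,dx\le Cr-1 .
$$
This is impossible, because $m\le A$ and $r\to0$.

**Step 2: conclusion.** By (3.2), $|u(y)-u(x_0)|\le C|y-x_0|^{1+\alpha}$ for all $x_0\in Z$ and all $y$. Let $\zeta_r=r^{-2}\zeta(\cdot/r)$ with $r\le1$. If $B(x,r)$ misses $Z$, then $\rho_*$ is constant on it and $\nabla(\rho_*\star\zeta_r)(x)=0$. Otherwise pick $x_0\in Z\cap B(x,r)$. Then
$$
|\nabla(\rho_*\star\zeta_r)(x)|\le\|\nabla f\|_\infty+\Big|\int\big(u(y)-u(x_0)\big)\,\Lambda\nabla\zeta_r(x-y)\,dy\Big|\le Cr^{\alpha-1},
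$$
since $|\Lambda\nabla\zeta_r(z)|\le C(r+|z|)^{-4}$. This bound for all $r\le1$ gives the Hölder estimate.

As $\Lambda u\in C^\alpha$, we get $u\in C^{1,\alpha}$. On $\{\rho_*\notin\mathbb N\}$ the function $u$ is locally constant, so $\rho_*=f-\Lambda u$ is smooth there. ∎

**Lemma 3.3 (Comparison).** *Let $(\rho_*,u)$ and $(\rho_*',u')$ correspond to $\nu<\nu'$. Then $u\le u'$, $\rho_*\le\rho_*'$, and $\rho_*+u<\rho_*'+u'$ everywhere.*

*Proof.* At any minimum point of $u'-u$,
$$
\rho_*'-\rho_*=\nu'-\nu-\Lambda(u'-u)>0 ,
$$
so $u'\ge u$ there by monotonicity of $\partial p$. Hence $u'\ge u$ everywhere. Points where $u'=u$ are minima, so $\rho_*'>\rho_*$ at such points. Where $u'>u$, monotonicity gives $\rho_*'\ge\rho_*$. ∎

### 3.2. The percolation level

The functional $\operatorname{Perc}$ is monotone and $1$-Lipschitz for the uniform norm. It commutes with composition on the left by continuous nondecreasing functions.

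**Lemma 3.4 (Bounded islands).** *If $g$ is continuous and square symmetric, the components of $\{g\ne\operatorname{Perc}(g)\}$ have diameter at most $\sqrt2L_0$.*

*Proof.* The function $g$ is invariant under reflection in the horizontal and vertical lines through the points of $\frac{L_0}2\mathbb Z^2$. Repeated reflection extends a crossing to a periodic horizontal curve on which $g$ takes the same values. The diagonal symmetry turns this into a vertical curve. A horizontal and a vertical curve must meet, so $\min_{\mathcal C}g\le\max_{\mathcal C'}g$ for any two crossings.

It follows that neither $\{g>\operatorname{Perc}(g)\}$ nor $\{g<\operatorname{Perc}(g)\}$ contains a crossing. A component of diameter larger than $\sqrt2L_0$ would contain a path between two consecutive mirror lines, and a symmetry would map that path to a crossing. ∎

*Proof of Theorem 2.6(a).* We write $u_\nu$ to display the dependence on $\nu$.

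**Step 1: continuity.** By Lemma 3.3, $\sigma$ is nondecreasing and $\operatorname{av}|\rho_*'-\rho_*|=\nu'-\nu$. With Lemma 3.2, this shows that $\rho_*$ depends continuously on $\nu$ in the uniform norm, and tends to $0$ as $\nu\to0$. The bound on $\sigma-\nu$ follows from Lemma 3.1. Thus each $\mathcal P_n$ with $n\ge1$ is a non-empty compact interval.

**Step 2: strict monotonicity.** Both $u=(1+\partial p)^{-1}(\rho_*+u)$ and $\rho_*$ are continuous nondecreasing functions of $\rho_*+u$. Hence
$$
\sigma(\nu)\in\partial p(\operatorname{Perc}(u_\nu)),\qquad\sigma(\nu)+\operatorname{Perc}(u_\nu)=\operatorname{Perc}(\rho_*+u_\nu).
$$
By Lemma 3.3 and periodicity, the last quantity is strictly increasing in $\nu$. A non-integer value of $\sigma$ determines $\operatorname{Perc}(u_\nu)$, so it is taken only once. On $\mathcal P_n$, the number $\operatorname{Perc}(u_\nu)$ is strictly increasing and lies in $\overline{\mathcal I_n}$. Therefore
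$$
\nu\in\operatorname{int}\mathcal P_n\quad\Longrightarrow\quad\operatorname{Perc}(u_\nu)\in\mathcal I_n. \tag{3.3}
$$

**Step 3: plateaux have positive length.** Suppose that $\mathcal P_n=\{\nu_1\}$ with $n\ge1$. Then $\operatorname{Perc}(u_\nu)\le2n-1$ for $\nu<\nu_1$, and $\operatorname{Perc}(u_\nu)\ge2n+1$ for $\nu>\nu_1$. The one-sided limits $u_\pm$ of $u_\nu$ at $\nu_1$ are uniform, and both solve (2.1) at $\nu_1$. Hence $u_+=u_-+k$ for a constant $k\ge2$.

Since $\rho_*\in\partial p(u_-)\cap\partial p(u_-+k)$, the density is integer valued. Being continuous, it equals $n$. Then $2n-1\le u_-\le2n+1-k$, so $u_-$ is constant. By (2.1), $V$ is constant, a contradiction. ∎

### 3.3. Impurity potentials

**Lemma 3.5 (Screening by impurities).** *Under the assumptions of Corollary 2.5, there is $\nu_0(K,V_0,R)>0$ such that*
$$
|u+V-2n|\le1-V_0/2\qquad\text{whenever }n\ge1,\ |\nu-n|\le\nu_0 .
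$$

*Proof.* Constants here may depend on $V_0$ and $R$. Let $s=u+V$, so that $\Lambda s=\nu-\rho_*$. Suppose that $\max s=s(x_0)>2n+1-V_0/2$. Since $V\le3/2$, we have $u(x_0)>2n-1$, hence $\rho_*(x_0)\ge n$. Thus
$$
\int_{\mathbb R^2}\frac{s(x_0)-s(y)}{|x_0-y|^3}\,dy\le2\pi\nu_0, \tag{3.4}
$$
and the integrand is non-negative. As $s$ is uniformly Lipschitz, for small $\nu_0$ we get $s\ge s(x_0)-V_0/4$ on $B(x_0,R+1)$.

This disc contains a disc of radius $c$ on which $V\le-3V_0/4$. There $u>2n+1$, so $\rho_*\ge n+1$. Let $\zeta\geq0$ be a bump of integral $1$ supported in the small disc, with $|\Lambda\zeta(y)|\le C|y-x_0|^{-3}$. By (3.4),
$$
1-\nu_0\le-\int\zeta\,\Lambda s=\int\big(s(x_0)-s\big)\Lambda\zeta\le C\nu_0 .
$$
This is false for small $\nu_0$. The lower bound is proved in the same way at a minimum of $s$, using a disc on which $V\ge3V_0/4$ and hence $\rho_*\le n-1$. ∎

## 4. Landau quantization and the excess energy

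The estimates of this section hold at any fixed time, and we write $P$ for $P_t$.

### 4.1. Landau levels

We have $[P_1,P_2]=i$. Let $\Pi_n$ be the spectral projector of $P^2$ for the eigenvalue $2n+1$. Fix an integer $M=M(K)\ge2\|u\|_\infty+\nu+1$.

Call a one-body operator $B$ *local* if it acts on magnetic periodic functions through a kernel on $\mathbb R^2\times\mathbb R^2$ that satisfies
$$
|B(x,y)|\le G(x-y),\qquad G(z)=Cl_b^{-2}e^{-c|z|^2/l_b^2}.
$$
The planar kernel of $\Pi_n$ is $h^{-1}$ times a phase, a Laguerre polynomial and a Gaussian in $|x-y|/l_b$. So $\Pi_n$ and $P_a\Pi_n$ are local for $n\le M+2$. Adjoints and products of local operators are local, and so are their products with bounded periodic functions.

For $B$ local, Schur's test and the inequality $2|\psi(x)\psi(y)|\le|\psi(x)|^2+|\psi(y)|^2$ give
$$
\|[g,B]\|\le Cl_b\operatorname{Lip}g,\qquad
|\langle\psi,[g,B]\psi\rangle|\le\int_{\mathbb T_L}|\psi(x)|^2\int_{\mathbb R^2}G(z)\,|D_zg(x)|\,dz\,dx. \tag{4.1}
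$$
The kernel of $\Pi_n$ on the torus is a sum over images. Up to errors $O(e^{-cL^2/l_b^2})$, therefore, $h\Pi_n(x,x)$ equals $1$, and $h|\Pi_n(x,y)|^2$ equals the periodization of $q_n(x-y)$, where $q_n\le G$ is a radial probability density.

### 4.2. The Coulomb energy

For a configuration of distinct points, and a smooth periodic vector field $v$ with $\operatorname{div}v=0$, set
$$
\mu=h\sum_j\delta_{x_j},\qquad\xi=\mu-\rho_*,\qquad
F=\frac1{2L^2}\iint_{x\ne y}w(x-y)\,d\xi\,d\xi,
$$
$$
Q_v=\frac1{2L^2}\iint_{x\ne y}\big(v(x)-v(y)\big)\cdot\nabla w(x-y)\,d\xi\,d\xi .
$$
Note that $|\xi(\mathbb T_L)|\le h$.

We regularize $w$ by subtracting a Yukawa potential, as in [7]. Let $Y_r$ be the periodization of $y_r(x)=e^{-|x|/r}/(2\pi|x|)$, which has integral $r$, and write
$$
w=w_r+Y_r-rL^{-2}.
$$
The function $w_r$ is Lipschitz and has mean zero. Its symbol $\hat w_r(k)=|k|^{-1}-(|k|^2+r^{-2})^{-1/2}$, for $k\neq0$, decreases with $r$ and satisfies
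$$
\tfrac12\le|k|\,(1+r^2|k|^2)\,\hat w_r(k)\le1. \tag{4.2}
$$
In particular $|w_r|\le w_r(0)\le C/r$ for $r\le2$. We put $\mathcal D_r(\xi)=L^{-2}\iint w_r(x-y)\,d\xi\,d\xi\ge0$.

Estimates of the following type are due to Serfaty [25], and truncation by Bessel potentials is used for them in [17]. We need constants independent of $L$, so we include a proof.

**Lemma 4.1 (Modulated Coulomb energy).** *For $l_b\le r\le2$,*
$$
\frac12\mathcal D_r(\xi)+\frac{h^2}{L^2}\sum_{j<k}Y_r(x_j-x_k)\le F+Cr. \tag{4.3}
$$
*Moreover $|Q_v|\le C\|v\|_{C^2}\,(|F|+l_b)$.*

*Proof.* Insert the decomposition of $w$ in $F$. Restoring the diagonal in the $w_r$ term costs $h^2Nw_r(0)/L^2\le Ch/r\le Cr$. The constant term, and the $Y_r$ terms that involve $\rho_*$, are $O(r)$. This gives (4.3).

For $Q_v$, use the decomposition with $r=l_b$. Since $|x||\nabla y_r|\le2y_{2r}$, the Yukawa part of the kernel is bounded by $C\|v\|_{C^1}Y_{2r}$. Its contribution is controlled by (4.3).

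The remaining kernel $(v(x)-v(y))\cdot\nabla w_r(x-y)$ is continuous and vanishes on the diagonal. By mollification, it suffices to prove
$$
\Big|\int\xi\,v\cdot\nabla w_r\star\xi\Big|\le C\|v\|_{C^2}L^2\mathcal D_r(\xi) \tag{4.4}
$$
for smooth $\xi$. Adding a constant to $\xi$ changes neither side, so assume it has mean zero. On $\mathbb T_L\times\mathbb R$, let $\Phi$ be the decaying solution of
$$
-\Delta(1-r^2\Delta)\Phi=2\,\xi\otimes\delta_0 .
$$
Then $\Phi(\cdot,0)=w_r\star\xi$, and for $\zeta\in H^2$,
$$
2\int\xi\,\zeta(\cdot,0)=\int\big(\nabla\Phi\cdot\nabla\zeta+r^2\nabla^2\Phi:\nabla^2\zeta\big).
$$
The choice $\zeta=\Phi$ gives $2L^2\mathcal D_r(\xi)=\int(|\nabla\Phi|^2+r^2|\nabla^2\Phi|^2)$. Now choose $\zeta=v\cdot\nabla_x\Phi$. The terms in which $v$ is not differentiated integrate to zero, because $\operatorname{div}v=0$. The others are bounded by $C\|v\|_{C^2}\int(|\nabla\Phi|^2+r^2|\nabla^2\Phi|^2)$. This proves (4.4). ∎

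### 4.3. Coercivity

For a normalized state $\Psi$ of finite energy, let $\mathbb E$ denote expectation with respect to $|\Psi|^2$, and define
$$
\eta=\rho-\rho_*,\qquad
\mathcal G=\frac h{L^2}\langle\Psi,H(t)\Psi\rangle-\mathcal E[\rho_*]+C_0\,l_b^{1/2}.
$$

**Proposition 4.2 (What the excess energy controls).** *If $C_0=C_0(K)$ is large enough, then $\mathcal G\ge l_b^{1/2}$ and*
$$
\mathbb E|F|+\langle P^2\Pi_{>M}\rangle\le C\mathcal G. \tag{4.5}
$$
*For smooth periodic $g$,*
$$
|\operatorname{av}(g\eta)|\le C\big(\|g\|_{1/2}+l_b\|g\|_{C^2}\big)\sqrt{\mathcal G}. \tag{4.6}
$$
*If $g$ is Lipschitz, periodic and supported where $\operatorname{dist}(u,2\mathbb N+1)\ge\kappa$, with $0<\kappa\le1$, then*
$$
|\operatorname{av}(g\eta)|\le C\kappa^{-1}\|g\|_{W^{1,\infty}}\,\mathcal G. \tag{4.7}
$$

*Proof.* Use $V+w\star\rho_*=\lambda-u$ and $p^*(\rho_*)=u\rho_*-p(u)$. This gives
$$
\frac h{L^2}\langle\Psi,H\Psi\rangle-\mathcal E[\rho_*]=\mathbb E[F]+\mathcal K[\gamma]+O(h),\qquad
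\mathcal K[\gamma]:=\langle P^2-u\rangle+\operatorname{av}p(u). \tag{4.8}
$$
By (4.3), $F\ge-Cl_b$.

Let $m_n(x)=h(\Pi_n\gamma\Pi_n)(x,x)$. The Pauli principle gives $0\le m_n\le1+Cl_b$. By (4.1), the off-diagonal Landau blocks of a Lipschitz function $g$ are small, so
$$
\langle g\rangle=\sum_{n\le M}\operatorname{av}(g\,m_n)+\langle\Pi_{>M}\,g\,\Pi_{>M}\rangle+O(l_b\operatorname{Lip}g). \tag{4.9}
$$
Apply this to $g=u$, and note that $P^2\ge2\|u\|_\infty$ on the range of $\Pi_{>M}$. We obtain
$$
\mathcal K[\gamma]+Cl_b\ge\frac12\langle P^2\Pi_{>M}\rangle+\sum_{n\le M}\operatorname{av}\Big(|2n+1-u|\,\big|m_n-\mathbb 1_{\{u>2n+1\}}\big|\Big). \tag{4.10}
$$
This proves $\mathcal G\ge l_b^{1/2}$ and (4.5). On the support of the function $g$ in (4.7) we have $\rho_*=\sum_n\mathbb 1_{\{u>2n+1\}}$. So (4.7) follows from (4.9) and (4.10).

Finally $\eta=\mathbb E[\xi]$, so Jensen's inequality and (4.3) give $\mathcal D_{l_b}(\eta)\le C\mathcal G$. Also $|\operatorname{av}\eta|\le h$. The Cauchy–Schwarz inequality in Fourier variables and (4.2) yield (4.6). ∎

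**Lemma 4.3 (Energy of the initial state).** *For admissible data, $\mathcal G(0)\le C|E|^2$.*

*Proof.* Since $l_b^{1/2}\le|E|^2$, it suffices to show that $hL^{-2}\inf\operatorname{spec}H(0)\le\mathcal E[\rho_*]+Cl_b$.

Lieb's variational principle [19] states that, for a non-negative pair potential, the fermionic ground state energy is at most the Hartree–Fock energy of any $0\le\gamma\le1$ with trace $N$. We apply it to $w+C\ge0$ and drop the exchange term. The computation leading to (4.8) then gives
$$
\frac h{L^2}\inf\operatorname{spec}H(0)-\mathcal E[\rho_*]\le\mathcal K[\gamma]+\frac12\operatorname{av}(\eta\,w\star\eta)+Ch,\qquad\eta(x)=h\gamma(x,x)-\rho_*(x).
$$
Let $m_n^*=\min(1,(\rho_*-n)_+)$ and $\gamma_0=\sum_{n\le M}\Pi_nm_n^*\Pi_n$. Then $0\le\gamma_0\le1$ and $\operatorname{Tr}\gamma_0=N+O(1)$. A convex combination with $0$ or $\Pi_{\le M}$, with weight $O(h/L^2)$, gives an operator $\gamma$ of trace exactly $N$. For this operator,
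$$
\eta=\sum_{n\le M}(q_n\star m_n^*-m_n^*)+O(h/L^2).
$$
We have $\sum_n(2n+1-u)m_n^*=-p(u)$ and $q_n\star u=u+O(l_b)$. Hence $\mathcal K[\gamma]=O(l_b)$. Moreover $|1-\hat q_n(k)|^2/|k|\le Cl_b$, and non-zero wave vectors satisfy $|k|\ge2\pi/L$. Hence $\operatorname{av}(\eta\,w\star\eta)\le Cl_b$. ∎

## 5. Semi-classical dynamics of the current

Hardy's inequality holds for odd functions in the plane. So $|x_j-x_k|^{-1}$ maps antisymmetric $H^1$ functions to $L^2$, the operator $H(t)$ is self-adjoint on $H^2$, and its propagator preserves $H^1$ and $H^2$. The computations below are justified for $H^2$ solutions, and their integrated forms extend to $H^1$ by density.

Since $\partial_tP_t=-E/l_b$, the energy balance is
$$
\mathcal G(t)=\mathcal G(0)-E\cdot\int_0^tJ(s)\,ds. \tag{5.1}
$$

**Proposition 5.1 (Balance law for the current).** *Let $|\mathbf e|=1$ and $\phi\in C^\infty(\mathbb T_L;\mathbb R)$. Set*
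$$
v=(\mathbf e+\nabla\phi)^\perp,\qquad g_v=v\cdot\nabla u+w\star\operatorname{div}(\rho_*v).
$$
*Then*
$$
\mathbf e\cdot\int_0^tJ=-\Big[\operatorname{av}(\phi\eta)\Big]_0^t+\int_0^t\Big(\operatorname{av}(g_v\eta)-\operatorname{av}(\rho\,v\cdot E)\Big)ds+\mathcal R(t), \tag{5.2}
$$
*where, with a constant depending only on $K$ and $\|\phi\|_{C^3}$,*
$$
|\mathcal R(t)|\le C\int_0^t\mathcal G+Cl_b^{1/2}\Big(\sqrt{\mathcal G(t)}+\sqrt{\mathcal G(0)}\Big).
$$

We first estimate the oscillation of the full potential on the scale of a cyclotron orbit. Let
$$
U_j(x)=V(x)+h\sum_{k\ne j}w(x-x_k).
$$

**Lemma 5.2 (Oscillation of the potential).** *For every configuration of distinct points,*
$$
\frac h{L^2}\sum_j\int G(z)\,|D_zU_j(x_j)|\,dz\le C\big(|F|+l_b^{1/2}\big).
$$

*Proof.* Up to an additive constant,
$$
U_j=-u-Y_1\star\rho_*-hw_1(\cdot-x_j)+h\sum_{k\ne j}Y_1(\cdot-x_k)+w_1\star\xi .
$$
The increments of the first three terms are at most $C(|z|^{1/2}+h)$. They contribute $O(l_b^{1/2})$.

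**Step 1: nearby particles.** With $s=l_b^{1/2}$ we have
$$
\int G(z)\,|D_zy_1(x)|\,dz\le C\big(y_s(x)+s\,y_2(x)\big).
$$
For $|x|\le s$ this follows from $G\star y_1\le C/|x|$. For $|x|\ge s$, use the mean value theorem when $|z|\le|x|/2$, and the Gaussian decay of $G$ otherwise. Periodizing and applying (4.3) with $r=s$ and $r=2$, we bound the contribution of the fourth term by $C(|F|+s)$.

**Step 2: the long-range field.** Partition $\mathbb T_L$ into squares $\Box$ of side between $1/2$ and $1$. By (4.3) with $r=1$,
$$
\sum_\Box\mu(\Box)^2\le CL^2(1+|F|).
$$
By the Sobolev embedding on each square, and (4.2),
$$
\sum_\Box\sup_\Box|D_zw_1\star\xi|^2\le C\|D_zw_1\star\xi\|_{H^{5/4}}^2\le CL^2\big(|z|^{1/2}+|z|\big)\mathcal D_1(\xi).
$$
Also $\mathcal D_1(\xi)\le\mathcal D_{l_b}(\xi)\le C(|F|+l_b)$. By the Cauchy–Schwarz inequality, the last term contributes at most
$$
Cl_b^{1/4}(1+|F|)^{1/2}(|F|+l_b)^{1/2}\le C\big(|F|+l_b^{1/2}\big).\qquad ∎
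$$

*Proof of Proposition 5.1.* Constants may depend on $\|\phi\|_{C^3}$, and repeated indices $\alpha,\beta\in\{1,2\}$ are summed.

**Step 1: an exact identity.** Since $\operatorname{div}v=0$, the operator $O=\phi+l_b\,v\cdot P$ is symmetric. Using $[P,g]=-il_b\nabla g$ and $[P^2,P]=2iP^\perp$, we find
$$
\frac i{l_b^2}[P^2,O]=-\frac2{l_b}\,\mathbf e\cdot P+S,\qquad
S=P_\alpha\tau_{\alpha\beta}P_\beta,\qquad\tau_{\alpha\beta}=\partial_\alpha v_\beta+\partial_\beta v_\alpha .
$$
Also $\partial_tO=-v\cdot E$. The Heisenberg equation therefore reads
$$
\mathbf e\cdot J+\frac d{dt}\langle O\rangle=\langle S\rangle-\operatorname{av}(\rho\,v\cdot E)-\mathbb E\Big[\frac h{L^2}\sum_jv(x_j)\cdot\nabla U_j(x_j)\Big]. \tag{5.3}
$$
By (4.5), $\langle P^2\rangle\le C(1+\mathcal G)$. Since $\mathcal G\ge l_b^{1/2}$, this gives $\langle O\rangle=\operatorname{av}(\phi\rho)+O(l_b^{1/2}\sqrt{\mathcal G})$.

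**Step 2: the force.** We symmetrize the pair force and expand $\mu=\rho_*+\xi$, using two identities. The first is
$$
\int\big(v(x)-v(y)\big)\cdot\nabla w(x-y)\rho_*(y)\,dy=\big(v\cdot\nabla w\star\rho_*-w\star\operatorname{div}(\rho_*v)\big)(x).
$$
The second is $\int\rho_*\,v\cdot\nabla u=\int v\cdot\nabla p(u)=0$. The result is
$$
\frac h{L^2}\sum_jv(x_j)\cdot\nabla U_j(x_j)=Q_v-L^{-2}\int g_v\,d\xi .
$$
By Lemma 4.1 and (4.5), the expectation of this is $-\operatorname{av}(g_v\eta)+O(\mathcal G)$.

**Step 3: the cyclotron stress.** It remains to show that $\int_0^t\langle S\rangle$ can be included in $\mathcal R$. Put $\Pi=\Pi_{\le M+2}$. Then
$$
S-\Pi S\Pi=\Pi_{>M}(S-\Pi S\Pi)\Pi_{>M}+\big(\Pi_{\le M}S\,\Pi_{>M+2}+\text{adjoint}\big).
$$
The expectation of the first term is $O(\langle P^2\Pi_{>M}\rangle)=O(\mathcal G)$. Each factor $P_\alpha$ changes the Landau index by one, so
$$
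\Pi_{\le M}S\,\Pi_{>M+2}=[\Pi_{\le M}P_\alpha,\tau_{\alpha\beta}]\,P_\beta\Pi_{>M+2}.
$$
By (4.1), its expectation is $O(l_b\langle P^2\rangle^{1/2})=O(\mathcal G)$.

For the diagonal blocks, $\Pi_n(P_\alpha P_\beta+P_\beta P_\alpha)\Pi_n=(2n+1)\delta_{\alpha\beta}\Pi_n$, while $\tau$ is symmetric and traceless. Commuting $\tau$ to the left gives $\|\Pi_nS\Pi_n\|\le Cl_b$ for $n\le M+2$. Altogether,
$$
\langle S\rangle=\langle i[P^2,B]\rangle+O(\mathcal G),\qquad
B:=\sum_{\substack{m,n\le M+2\\ m\ne n}}\frac{\Pi_mS\,\Pi_n}{2i(m-n)} .
$$
The operator $B$ is local. Its planar kernel depends on time by conjugation with $e^{itE\cdot x/l_b^2}$, so $l_b^2\partial_tB=i[E\cdot x,B]$ has norm $O(l_b)$. Hence
$$
\langle i[P^2,B]\rangle=l_b^2\frac d{dt}\langle B\rangle-\frac h{L^2}\sum_j\langle\Psi,i[U_j(x_j),B_j]\Psi\rangle+O(l_b).
$$
Apply the second bound of (4.1) in the variable $x_j$, then Lemma 5.2 and (4.5). The middle term is $O(\mathcal G)$. The first term integrates in time to $O(l_b^2)$. Integrating (5.3) now gives (5.2). ∎

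## 6. Stability and proofs of the main results

In both arguments below, $\phi$ is chosen so that $v$ vanishes away from a percolating set. Given a periodic family of bounded disjoint open sets $\Omega$, called islands, we pick points $x_\Omega\in\Omega$ compatibly with the lattice translations. This is possible because no non-zero translation fixes a bounded set.

### 6.1. An incompressible network

*Proof of Theorem 2.4.* Constants may depend on $\kappa$ and $R$.

**Step 1: the test function.** Let $d=\operatorname{dist}(u,\mathbb R\setminus\mathcal I_n)$, an $A$-Lipschitz function. The islands are the components of $\{d<\kappa\}$. Let $\chi$ be a Lipschitz cut-off equal to $1$ on $[0,\kappa/2]$ and to $0$ on $[\kappa,\infty)$. Define
$$
\phi_0(x)=-\chi(d(x))\,\mathbf e\cdot(x-x_\Omega)\quad\text{for }x\in\Omega,\qquad\phi_0=0\quad\text{outside the islands}.
$$
This function is periodic and bounded by $R$, and $\mathbf e+\nabla\phi_0=0$ on $\{d<\kappa/2\}$. Let $\phi$ be its mollification at radius $\kappa/(4A)$. Then $\|\phi\|_{C^3}\le C$, and $v$ is supported in $\{d\ge\kappa/4\}$.

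In particular $\rho_*v=nv$. Therefore $g_v=v\cdot\nabla u$ and $-\operatorname{av}(\rho_*v\cdot E)=n\,\mathbf e\cdot E^\perp$. Moreover $\rho_*=n$ within distance $c$ of any $x\in\operatorname{supp}v$, so
$$
|\nabla^2u(x)|\le|\nabla^2V(x)|+C\int_{|x-y|\ge c}\frac{|\rho_*(y)-n|}{|x-y|^3}\,dy\le C .
$$
Thus $\|g_v\|_{W^{1,\infty}}\le C$.

**Step 2: Grönwall's lemma.** In (5.2), estimate the terms $g_v\eta$ and $(v\cdot E)\eta$ by (4.7), and the term $\phi\eta$ by (4.6). As $\mathbf e$ is arbitrary,
$$
\Big|\int_0^tJ-ntE^\perp\Big|\le C\Big(\sqrt{\mathcal G(t)}+\sqrt{\mathcal G(0)}+\int_0^t\mathcal G\Big). \tag{6.1}
$$
The Hall current does no work, since $E\cdot E^\perp=0$. So (5.1), (6.1) and Lemma 4.3 give
$$
\mathcal G(t)\le C|E|^2+C|E|\sqrt{\mathcal G(t)}+C|E|\int_0^t\mathcal G .
$$
By Young's inequality and Grönwall's lemma, $\mathcal G(t)\le C|E|^2e^{C|E|t}$. Inserting this in (6.1) proves (2.2). ∎

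*Proof of Corollary 2.5.* By Lemma 3.5, $|u-2n|\le1-V_0/4$ wherever $|V|\le V_0/4$. Hence Theorem 2.4 applies with $\kappa=V_0/4$. ∎

### 6.2. A compressible network

The next statement uses no reflection symmetry.

**Proposition 6.1 (Transport along a percolating level).** *Let $V$ be smooth and $L_0\mathbb Z^2$-periodic. Assume that, for some $\sigma\notin\mathbb N$, the components of $\{\rho_*\ne\sigma\}$ have diameter at most $R$. Then (2.3) holds with $\sigma(\nu)$ replaced by $\sigma$.*

*Proof.* Constants may depend on $R$. Those denoted $C_T$ may also depend on $T$, $V$ and $\nu$, but not on the admissible data.

**Step 1: the test function.** Let $T$ be so large that $\epsilon:=1/T<\operatorname{dist}(\sigma,\mathbb N)$. By Lemma 3.2, $\rho_*$ is smooth near the layer $\{|\rho_*-\sigma|\le\epsilon\}$, and $u$ is locally constant there. Set
$$
\omega^2=\operatorname{av}\big(|\nabla\rho_*|^2\,\mathbb 1_{\{|\rho_*-\sigma|\le\epsilon\}}\big),\qquad\theta(T)=\epsilon+\omega .
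$$
Since $\nabla\rho_*=0$ almost everywhere on $\{\rho_*=\sigma\}$, we have $\theta(T)\to0$ as $T\to\infty$. Note also that $\theta T\ge1$.

Let $0\le\chi\le1$ be smooth, equal to $0$ on $[-1/2,1/2]$ and to $1$ outside $(-1,1)$. The islands are now the components of $\{\rho_*\ne\sigma\}$. Define
$$
\phi(x)=-\chi\Big(\frac{\rho_*(x)-\sigma}\epsilon\Big)\,\mathbf e\cdot(x-x_\Omega)\quad\text{for }x\in\Omega,\qquad\phi=0\quad\text{outside the islands}.
$$
This function is smooth and $L_0\mathbb Z^2$-periodic, and
$$
v=(1-\chi)\,\mathbf e^\perp-\epsilon^{-1}\chi'\;\mathbf e\cdot(x-x_\Omega)\,\nabla^\perp\rho_*
$$
is supported in the layer. Hence $v\cdot\nabla u=0$.

The large term in $v$ is tangent to the level lines of $\rho_*$. Therefore
$$
\operatorname{div}(\rho_*v)=\mathbf e^\perp\cdot\nabla\Theta,\qquad\Theta:=\int_0^{\rho_*-\sigma}\big(1-\chi(s/\epsilon)\big)\,ds .
$$
The function $\Theta$ is smooth, with $|\Theta|\le\epsilon$ and $\operatorname{av}|\nabla\Theta|^2\le\omega^2$. Using $\|g\|_{1/2}^4\le\operatorname{av}(g^2)\operatorname{av}(|\nabla g|^2)$, we obtain
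$$
\|\phi\|_{1/2}^2\le C\theta T,\qquad\|g_v\|_{1/2}^2\le\|\Theta\|_{1/2}^2\le\frac\theta T,\qquad\operatorname{av}\big(|\rho_*-\sigma|\,|v|\big)\le C\theta. \tag{6.2}
$$
In addition, $\|\phi\|_{C^3}+\|g_v\|_{C^2}\le C_T$.

**Step 2: closing the energy estimate.** Let $m^2=\max_{[0,T]}\mathcal G$. Since $\operatorname{av}v=\mathbf e^\perp$, (6.2) gives
$$
-\operatorname{av}(\rho_*v\cdot E)=\sigma\,\mathbf e\cdot E^\perp+O(\theta|E|).
$$
We bound the terms of (5.2) that contain $\eta$ by (4.6) and (6.2). As $l_b^{1/2}\le|E|$, we get for all $t\le T$
$$
\Big|\int_0^tJ-\sigma tE^\perp\Big|\le C\theta T|E|+C\sqrt{\theta T}\,m+C_T\big(m^2+|E|^2\big). \tag{6.3}
$$
Together with (5.1) and Lemma 4.3, this yields
$$
m^2\le C\theta T|E|^2+C\sqrt{\theta T}\,|E|\,m+C_T|E|\big(m^2+|E|^2\big).
$$
If $C_T|E|\le1/4$, it follows that $m^2\le C\theta T|E|^2$. Then (6.3) gives
$$
|J_T-\sigma E^\perp|\le C\theta(T)\,|E|
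$$
for all admissible data with $|E|\le1/(4C_T)$. Since $\theta(T)\to0$, the proposition follows. ∎

*Proof of Theorem 2.6(b).* If $\sigma(\nu)\notin\mathbb N$, apply Lemma 3.4 to $\rho_*$, and then Proposition 6.1.

Otherwise $\nu$ is interior to some $\mathcal P_n$. By (3.3),
$$
\kappa:=\min\big(1,\operatorname{dist}(\operatorname{Perc}(u),\mathbb R\setminus\mathcal I_n)\big)>0 .
$$
The set considered in Theorem 2.4 is then contained in $\{u\ne\operatorname{Perc}(u)\}$, whose components are uniformly bounded by Lemma 3.4. Hence (2.2) gives $|J_T-nE^\perp|\le C|E|/T$ whenever $|E|\le1/T$, and (2.3) follows. ∎
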